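# How Well Can the Sparse Principal Component Be Approximated?

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sparse PCA asks for the $K$-sparse unit vector that maximizes the quadratic form of an $N\times N$ positive semidefinite matrix of rank $D$. It is solvable exactly in polynomial time when $D$ is constant. We study what polynomial time can achieve when $D$ is not constant, and prove three results.

1. Under the planted clique hypothesis, the approximation ratios $K^{1/2-\varepsilon}$, $D^{1/2-\varepsilon}$ and $N^{1/4-\varepsilon}$ are impossible. The ratio $\sqrt{\min(K,D)}$ is achievable, so this determines the optimal exponent in both the sparsity and the rank.
2. The ratio $N^{2/7+\varepsilon}$ is achievable in deterministic polynomial time. This improves the ratio $N^{1/3}$ of Chan, Papailiopoulos and Rubinstein.
3. For every $\varepsilon>0$, the ratio $\exp((\ln N)^{1-\varepsilon})$ is impossible unless 3SAT with $m$ clauses can be solved in time $\exp(m^{1-\Omega(1)})$. The same holds for the $2\to4$ matrix norm, for which the previous hardness factor was $\exp((\ln N)^{1/2-\varepsilon})$.

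## 1. Introduction

Let $A$ be a rational positive semidefinite (PSD) $N\times N$ matrix of rank $D$, and let $1\le K\le N$. Define
$$\mathrm{OPT}_K(A)=\max\{x^TAx:\ \|x\|_2=1,\ \|x\|_0\le K\}.$$
An algorithm has *ratio* $\alpha$ if it outputs a value in $[\mathrm{OPT}_K/\alpha,\mathrm{OPT}_K]$. Our algorithms also output a support attaining that value. Our lower bounds apply even to algorithms that output only the value.

Asteris, Papailiopoulos and Karystinos [1] solve the problem exactly in $O(N^{D+1})$ operations for constant $D$. For unbounded rank the problem is NP-hard. The basic question is then how much of the optimal variance an efficient algorithm can guarantee.

### Previous results

**Algorithms.** Chan, Papailiopoulos and Rubinstein [2] achieve the ratio $\min(\sqrt K,N/K)\le N^{1/3}$. They ask whether ideas from densest $k$-subgraph can improve it. To our knowledge it has remained the best general guarantee. Later work obtains better ratios under extra assumptions on the instance [3] or by enlarging the support [4].

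**Hardness for PSD inputs.** The same paper [2] proves NP-hardness of some constant ratio. It also proves hardness of every constant ratio under the Small-Set Expansion hypothesis.

Reductions from planted clique to the spiked covariance model [5, 6] concern detection of the spike. As explained in [2], the reduction of [5] does not exclude even the ratio $1+o(1)$, and [2] describes this as an apparent barrier for planted clique reductions.

**Hardness for indefinite inputs.** Tang, Han and Zhang [7] obtain a planted clique lower bound of nearly $\sqrt K$ for the sparse spectral norm of general matrices. Their hard instance is the centered adjacency matrix, which is indefinite. Shifting it to be PSD destroys the gap.

**The $2\to4$ norm.** For $\|V\|_{2\to4}=\max_{\|w\|_2=1}\|Vw\|_4$, Barak et al. [8] reduce from 3SAT to obtain the hardness factor $\exp((\ln N)^{1/2-\varepsilon})$. Hopkins and Tiegel [9] give a recent account in which this is still the best hardness factor.

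### New results

The **planted clique hypothesis** says the following. For every fixed $\gamma\in(0,1/2)$, no randomized polynomial-time algorithm distinguishes $G(m,1/2)$ from $G(m,1/2)$ with a clique planted on a random set of $\lceil m^{1/2-\gamma}\rceil$ vertices, with success probability at least $2/3$ in each case for all large $m$.

**Theorem 1 (optimal exponents in sparsity and rank).** The ratio $\sqrt{\min(K,D)}$ is achievable in deterministic polynomial time. Under the planted clique hypothesis, for every $\varepsilon>0$, no randomized polynomial-time algorithm achieves any of the ratios
$$K^{1/2-\varepsilon},\qquad D^{1/2-\varepsilon},\qquad N^{1/4-\varepsilon}.$$
More generally, fix rationals $p\in(0,1)$ and $q\in(0,1]$, and put $\mu=\min(p,q,1-p)$. Under the same hypothesis, the ratio $N^{\mu/2-\varepsilon}$ is impossible on instances with $K=\lfloor N^p\rfloor$ and $D\le N^q$.

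The upper and lower exponents agree whenever $\min(p,q)\le1-p$. This includes every polynomial sparsity $K\le\sqrt N$, with every polynomial bound on the rank.

**Theorem 2 (beating $N^{1/3}$).** For every integer $t\ge1$, a deterministic algorithm achieves the ratio $2N^{2/7+1/(6t)}$ for all $A$ and $K$. Its running time is $N^{O(t)}$ times a polynomial in the input length.

Our third result is a worst-case reduction.

**Theorem 3 (worst-case hardness).** The following statements hold both for sparse PCA and for the $2\to4$ norm of a matrix with $N$ rows.

* **(a)** Let $0<\varepsilon<1$. A polynomial-time algorithm with ratio $\exp((\ln N)^{1-\varepsilon})$ would solve 3SAT with $m$ clauses in time $\exp(O(m^{1-\varepsilon/5}))$.
* **(b)** For every $a>0$ there is an $a'>0$ such that a polynomial-time algorithm with ratio $N^{1/(\ln\ln N)^{a'}}$ would solve 3SAT with $m$ clauses in time $\exp(O(m/(\ln m)^a))$.

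Theorem 3 does not assume the Exponential Time Hypothesis. A refutation of that hypothesis has recently been announced, with running time $\exp(n\,\mathrm{poly}(\log\log n)/\sqrt{\log n})$ on $n$ variables (see [10]). That bound does not give the running time in (a), or the one in (b) for $a\ge1$.

Apart from standard facts, the proofs use two external theorems: a restricted isometry theorem in Section 3 and the quasilinear PCP theorem in Section 5.

## 2. Preliminaries and the square-root algorithm

Write $A=VV^T$, and let $v_1,\dots,v_N$ be the rows of $V$. Unmarked norms are Euclidean or operator norms, and $\circ$ is the entrywise product. For $S\subseteq[N]$, let $V_S$ be the submatrix with rows in $S$, and put
$$\lambda(S)=\|A_{SS}\|=\|V_S\|^2=\Big\|\sum_{i\in S}v_iv_i^T\Big\|.$$
The function $\lambda$ is monotone and subadditive. Its values are eigenvalues of rational matrices, so they can be compared in polynomial time.

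For $y\in\mathbb R^N$, let $\mathrm{top}(y)$ index the $K$ entries of largest absolute value, with ties broken by index. Let $\tau_K(y)$ be the sum of the squares of these entries. Exchanging two maxima gives the auxiliary unit vector formulation of [1]:
$$\mathrm{OPT}_K=\max_{|S|\le K}\lambda(S)=\max_{\|w\|=1}\tau_K(Vw).\tag{1}$$
For every $w$ we also have
$$\tau_K(Vw)\le\lambda(\mathrm{top}(Vw))\,\|w\|^2.\tag{2}$$

**Proof of the upper bound in Theorem 1.** The bound $\sqrt K$ is from [2], and the bound $\sqrt D$ is an easy addition.

Take a Cholesky factor $V$ with $D$ columns. Its columns are multiples of rational vectors computable in polynomial time. Try the supports $\mathrm{top}(Vw)$ for $w\in\{v_1,\dots,v_N,e_1,\dots,e_D\}$, noting that $Vv_i$ is the $i$th column of $A$. Let $\Lambda$ be the largest value of $\lambda$ found.

Let $S$ be an optimal support and put $G=V_S^TV_S$. By (2), every tested $w$ satisfies $w^TGw\le\Lambda\|w\|^2$.

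Taking $w=e_j$ and summing gives $\operatorname{tr}G\le D\Lambda$. Taking $w=v_i$ with $i\in S$ gives $\|v_i\|^4\le\Lambda\|v_i\|^2$, so $\operatorname{tr}G\le K\Lambda$. Therefore
$$\mathrm{OPT}_K^2\le\operatorname{tr}G^2=\sum_{i\in S}v_i^TGv_i\le\Lambda\operatorname{tr}G\le\min(K,D)\,\Lambda^2.\qquad\blacksquare$$

## 3. The lower bound in Theorem 1

The natural reduction, as in [5], takes $V$ to be an $n\times n$ block of the signed adjacency matrix. A planted $\kappa\times\kappa$ block of ones then contributes only $\kappa^2\ll n$, whereas each diagonal entry of $VV^T$ is already $n$.

We instead use all entrywise products of two rows. The planted block becomes $\kappa^2\times\kappa$. In the unplanted case the columns remain independent and isotropic, which keeps the optimum near $n$.

We use the following form of the restricted isometry theorem of Rudelson and Vershynin [11]; see [12, Theorem 12.31].

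**Fact 4.** There is an absolute constant $C_0$ with the following property. Let $\varphi_1,\dots,\varphi_L$ be orthonormal functions on a probability space, each bounded in absolute value by $1$. Let $\Phi\in\mathbb R^{n\times L}$ have as its rows the values of these functions at $n$ independent random points. If $n\ge C_0s\ln^4L$, then with probability at least $1-L^{-\ln^3L}$,
$$\|\Phi x\|^2\le\tfrac32n\|x\|^2\quad\text{for all }s\text{-sparse }x.$$

**Construction.** Given a graph on $m$ vertices, fix three disjoint vertex sets $X,Y,Z$, each of size $n=\lfloor m/3\rfloor$. Put $B_{uv}=1$ for edges and $B_{uv}=-1$ for non-edges. Define the $n^2\times n$ matrix $V$ by
$$V_{(i,j),\ell}=B_{i\ell}B_{j\ell}\qquad(i\in X,\ j\in Y,\ \ell\in Z).$$
Then $A=VV^T$ is an integer PSD matrix of rank at most $n$.

**Planted case.** With probability $1-o(1)$, the clique has at least $\kappa=\lfloor n^{1/2-\gamma}/4\rfloor$ vertices in each of $X,Y,Z$. Then $V$ contains an all-ones submatrix with $\kappa^2\le n$ rows and $\kappa$ columns. Its squared norm is $\kappa^3$, so
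$$\mathrm{OPT}_n(A)\ge\kappa^3=\Omega(n^{3/2-3\gamma}).\tag{3}$$

**Unplanted case.** Different columns of $V$ depend on disjoint sets of vertex pairs, so they are independent. Each is distributed as $(\xi_i\xi'_j)_{i,j}$, where $\xi,\xi'\in\{\pm1\}^n$ are independent and uniform.

The $n^2$ functions $\xi_i\xi_j'$ are orthonormal and bounded by $1$. Fact 4 therefore applies to $\Phi=V^T$ with $s=\lfloor n/(C_0\ln^4(n^2))\rfloor$. With probability $1-o(1)$ it gives $\mathrm{OPT}_s(A)\le3n/2$. By subadditivity of $\lambda$,
$$\mathrm{OPT}_n(A)\le\lceil n/s\rceil\cdot\tfrac32n=O(n\ln^4n).\tag{4}$$

**Adjusting the parameters.** Given $p$ and $q$, put
$$N=\lceil n^{1/\mu}\rceil,\qquad K=\lfloor N^p\rfloor\ge n,\qquad r=\lfloor K/n\rfloor.$$
Repeat each row of $V$ exactly $r$ times. This produces $rn^2\le Kn\le N^pN^{1-p}=N$ rows. Add zero rows to reach $N$ rows, and let $A'$ be the Gram matrix of the rows. Its rank is at most $n\le N^q$.

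By (1), $\mathrm{OPT}_{rn}(A')=r\,\mathrm{OPT}_n(A)$. Since $rn\le K\le2rn$,
$$r\,\mathrm{OPT}_n(A)\le\mathrm{OPT}_K(A')\le2r\,\mathrm{OPT}_n(A).$$

We may assume $\varepsilon<\mu/2$. Take $\gamma=\varepsilon/4$. By (3) and (4), the bounds on $\mathrm{OPT}_K(A')$ in the two cases differ by a factor $\Omega(n^{1/2-3\varepsilon/4}/\ln^4n)$. For large $n$ this exceeds $N^{\mu/2-\varepsilon}=O(n^{1/2-\varepsilon})$.

An algorithm with ratio $N^{\mu/2-\varepsilon}$ would therefore distinguish the two graph distributions. The three named ratios follow from the case $p=q=1/2$. $\blacksquare$

## 4. Proof of Theorem 2

The algorithm repeatedly applies partial contractions of the tensor $\sum_av_a^{\otimes4}$. Such contractions are used in dictionary learning [13] and for the $2\to q$ norm [9]. Enumerating a constant number of elements of the unknown support follows the spirit of the densest $k$-subgraph algorithm of Bhaskara et al. [14].

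The main new step is Lemma 5. It bounds the growth of the iterates on an arbitrary input, using only the fact that no tested support is good.

### The algorithm

Define sets of vectors in $\mathbb R^N$ by
$$Y_0=\{Ae_i:i\in[N]\},\qquad Y_{s+1}=\{A(Ae_i\circ Ae_j\circ y):\ i,j\in[N],\ y\in Y_s\}.$$
Output the support with the largest $\lambda$ among:

* the sets $\mathrm{top}(y)$ for $y\in Y_0\cup\dots\cup Y_{t-1}$;
* the parts of a fixed partition of $[N]$ into $M=\lceil N/K\rceil$ sets of size at most $K$.

There are $N^{O(t)}$ candidates. All the vectors are rational, with bit length polynomial in $t$ and the input length.

### Consequences of the tests

Assume $A\ne0$. Scaling $A$ does not change the candidates, so scale it so that the best candidate has $\lambda=1$. We must bound $\theta=\mathrm{OPT}_K\ge1$.

The partition and subadditivity give
$$\|V\|^2\le M,\qquad\|v_a\|\le1,\qquad|A_{ab}|\le1.\tag{5}$$

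Put $T_{ij}=V^T\operatorname{diag}(Vv_i\circ Vv_j)V$. Call $w$ *tested* if it is a scalar multiple of $T_{i_sj_s}\cdots T_{i_1j_1}v_{i_0}$ for some $0\le s<t$. Then $Vw$ is a multiple of a vector in $Y_s$.

For a nonzero tested $w$, put $J=\mathrm{top}(Vw)$. By (2),
$$\|V_J\|\le1,\qquad\tau_K(Vw)\le\|w\|^2,\qquad (Vw)_a^2\le\|w\|^2/K\ \ (a\notin J).\tag{6}$$
In particular, the candidate $J_a=\mathrm{top}(Ae_a)$ satisfies
$$\|V_{J_a}\|\le1,\qquad\tau_K(Ae_a)\le1,\qquad|A_{ab}|\le K^{-1/2}\ \ (b\notin J_a).\tag{7}$$

### A random branch of the enumeration

Let $x$ be an optimal vector and let $S$ be its support. Then $A_{SS}x_S=\theta x_S$. Put
$$c=V^Tx/\sqrt\theta,\qquad y=Vc.$$
Thus $\|c\|=1$ and $y_S=\sqrt\theta\,x_S$.

Choose $i\in S$ with probability $x_i^2$, and set $z=v_i/x_i$. Then
$$\mathbb Ez=\sqrt\theta\,c,\qquad\mathbb Ezz^T=G:=\sum_{i\in S}v_iv_i^T.$$
Let $Q=VGV^T$. By (5) and (7),
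$$Q_{aa}=\sum_{i\in S}A_{ai}^2\le1,\qquad\|G\|_F^2=\sum_{i\in S}Q_{ii}\le K,\qquad\operatorname{tr}G\le K.\tag{8}$$

For independent copies $z,z'$, define
$$T=V^T\operatorname{diag}(Vz\circ Vz')V.$$
Every realization of $T$ is a multiple of some $T_{ij}$. Its mean is
$$\bar T=\theta\,V^T\operatorname{diag}(y\circ y)V\succeq0,$$
and
$$c^T\bar Tc=\theta\sum_ay_a^4\ge\theta^3\sum_{i\in S}x_i^4\ge\theta^3/K.\tag{9}$$

**Lemma 5.** Every fixed tested vector $w$ satisfies
$$\mathbb E\|Tw\|^2\le R\|w\|^2,\qquad\text{where }R=4\big(M+M^2/\sqrt K\big).$$

*Proof.* Assume $\|w\|=1$. Write $Vw=u'+u''$, where $u'$ is the restriction of $Vw$ to $J=\mathrm{top}(Vw)$. Put $f=Vz\circ Vz'$. Then $\mathbb Ef_af_b=Q_{ab}^2$, and
$$Tw=V^T(f\circ u')+V^T(f\circ u'').$$

The vector $f\circ u'$ is supported on $J$. By (6) and (8),
$$\mathbb E\|V^T(f\circ u')\|^2\le\mathbb E\|f\circ u'\|^2=\sum_aQ_{aa}^2(u'_a)^2\le1.$$

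The entries of $u''$ have absolute value at most $K^{-1/2}$. Hence
$$\mathbb E\|V^T(f\circ u'')\|^2=\sum_{a,b}A_{ab}Q_{ab}^2u''_au''_b\le\frac1K\sum_{a,b}|A_{ab}|Q_{ab}^2.$$
Split the last sum according to whether $b\in J_a$. By (5), (7) and (8),
$$\sum_a\sum_{b\in J_a}|A_{ab}|Q_{ab}^2\le\sum_a\|V_{J_a}Gv_a\|^2\le\sum_a\|Gv_a\|^2=\|GV^T\|_F^2\le MK,$$
and
$$\sum_a\sum_{b\notin J_a}|A_{ab}|Q_{ab}^2\le K^{-1/2}\|VGV^T\|_F^2\le M^2\sqrt K.$$
Combining these bounds gives $\mathbb E\|Tw\|^2\le2(1+M+M^2/\sqrt K)\le R$. $\square$

### Completing the proof

Let $w_0$ be a copy of $z$, and let $w_s=T^{(s)}w_{s-1}$ for $1\le s\le t$. Here the $T^{(s)}$ are copies of $T$, and all choices are independent.

The vectors $w_0,\dots,w_{t-1}$ are always tested. Applying Lemma 5 conditionally at each step gives
$$\mathbb E\|w_t\|^2\le R^t\operatorname{tr}G\le KR^t.$$
Since $\bar T$ is PSD, Jensen's inequality and (9) give
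$$\mathbb E\langle c,w_t\rangle=\sqrt\theta\,c^T\bar T^{\,t}c\ge(\theta^3/K)^t.$$
We have $(\mathbb E\langle c,w_t\rangle)^2\le\mathbb E\|w_t\|^2$. Using $M\le2N/K$, we conclude that
$$\theta^6\le K^{2+1/t}R\le K^{1/t}\Big(8NK+\frac{16N^2}{\sqrt K}\Big).\tag{10}$$

There are three cases.

* If $K\le N^{4/7}$, then (8) gives $\theta=\|G\|\le\sqrt K\le N^{2/7}$.
* If $K\ge N^{5/7}$, then (5) gives $\theta\le M\le2N^{2/7}$.
* Otherwise $NK$ and $N^2/\sqrt K$ are both at most $N^{12/7}$. Then (10) gives $\theta^6\le24N^{12/7+1/t}$.

In every case $\theta\le2N^{2/7+1/(6t)}$. $\blacksquare$

## 5. Proof of Theorem 3

The theorem follows from an unconditional tradeoff between instance size and approximation gap.

**Proposition 6.** There are constants $a_0,c_0>0$ with the following property. Given a 3CNF formula with $m$ clauses and an integer $2\le d\le m$, one can compute a rational matrix $V$ and a number $B>0$ in time $\exp(O((m/d)(\ln m)^{a_0}))$ such that:

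* if the formula is satisfiable, then $\|V\|_{2\to4}^4\ge B$;
* otherwise, $\|V\|_{2\to4}^4\le B\exp(-c_0m/d^4)$.

Two ideas come from quantum proof systems. Assignments can be stored in the amplitudes of low-dimensional vectors [15, 16], and fourth moments can penalize entanglement [17, 8]. We store a separate group of variables in each tensor factor and remove the factors in an adaptively chosen order. The proof uses only real linear algebra.

We start from the quasilinear PCP theorem [18, 19], combined with the standard reduction to bounded occurrences [20].

**Fact 7.** There are constants $\Delta$ and $\delta\in(0,1)$ and a polynomial-time map from 3CNF formulas with $m$ clauses to 3CNF formulas with $m'$ clauses, where $m\le m'\le m(\ln m)^{O(1)}$, with the following properties. Each output clause has three distinct variables, and each variable occurs in at most $\Delta$ clauses. Satisfiable inputs have satisfiable outputs. For unsatisfiable inputs, every assignment violates at least $\delta m'$ output clauses.

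### Construction

Apply Fact 7. Greedily color the variables with $2\Delta+1$ colors so that variables sharing a clause have different colors. Split each color class into groups of $d-1$ variables, padding with unused variables where necessary. There are $b=O(m'/d)$ groups, and the variables of each clause lie in three different groups.

Give each group $g$ a *register* $\mathbb R^d$, with orthonormal basis $e_0$ and $(e_v)_{v\in g}$.

Write truth values as $\pm1$. Consider a clause $C$ that is satisfied when $z_{v_r}=s_r$ for some $r\in\{1,2,3\}$. On the registers of its three groups, define
$$t_C=(e_0-s_1e_{v_1})\otimes(e_0-s_2e_{v_2})\otimes(e_0-s_3e_{v_3}).$$

For $U\subseteq[b]$, let $L_U\subseteq(\mathbb R^d)^{\otimes U}$ be the subspace of tensors whose contraction with $t_C$ is zero for every clause $C$ with all three groups in $U$. Contractions on different registers commute. Hence contracting register $g\in U$ with any vector maps $L_U$ into $L_{U\setminus\{g\}}$.

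Let $\Omega$ be a multiset of at most $(2d)^4$ vectors in $\{\pm1\}^d$ whose coordinates are uniform and 4-wise independent. For example, take one bit of each of $d$ values of a random polynomial of degree at most three over $\mathbb F_{2^{\lceil\log_2d\rceil}}$. Define
$$F_U(x)=\mathbb E_{\omega\in\Omega^U}\Big\langle\bigotimes_{g\in U}\omega_g,\ x\Big\rangle^4.$$

Let $W$ be the matrix with rows $\Omega$. Let $P$ be the orthogonal projector onto $L_{[b]}$, which is a rational matrix. Put
$$V=W^{\otimes b}P,\qquad N=|\Omega|^b,\qquad\beta=3-2/d,\qquad B=N\beta^b.$$
These can be computed in time polynomial in $m$ and $(2d)^{4b}$, which is within the stated bound. By construction,
$$\|V\|_{2\to4}^4=N\max\{F_{[b]}(x):x\in L_{[b]},\ \|x\|\le1\}.\tag{11}$$

### A one-register identity

Let $x$ be a unit tensor. For a set of its registers, reshape $x$ into a matrix $X$ whose rows are indexed by those registers. Call $\rho=XX^T$ the *marginal* on that set. It is PSD with trace $1$. The contraction $x_u$ of those registers with a vector $u$ satisfies $\|x_u\|^2=u^T\rho u$.

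For the marginal $\rho$ of a single register, define
$$\operatorname{def}(\rho)=(1-\operatorname{tr}\rho^2)+\sum_j(\rho_{jj}-1/d)^2\ \ge0.$$
By 4-wise independence,
$$\mathbb E_{\omega\in\Omega}(\omega^T\rho\,\omega)^2=1+2\sum_{j\ne k}\rho_{jk}^2=\beta-2\operatorname{def}(\rho).\tag{12}$$

### Completeness

For a satisfying assignment $z$, take
$$x=\bigotimes_g\frac1{\sqrt d}\Big(e_0+\sum_{v\in g}z_ve_v\Big).$$
Each clause has a true literal, and the corresponding factor of $t_C$ is orthogonal to that register's vector. Thus $x\in L_{[b]}$.

Every one-register marginal of $x$ has $\operatorname{def}=0$. Since $x$ is a product, (12) gives $F_{[b]}(x)=\beta^b$.

### Soundness

Suppose the formula is unsatisfiable. Put
$$h=\Big\lceil\frac{\delta m'}{\Delta d}\Big\rceil,\qquad\eta=\frac1{8d^3}.$$
Since $m'\le\Delta db$, we have $h\le b$.

**Lemma 8.** If $|U|>b-h$, then every unit tensor $x\in L_U$ has a register $g\in U$ whose marginal satisfies $\operatorname{def}(\rho_g)\ge\eta$.

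*Proof.* Suppose $\operatorname{def}(\rho_g)<\eta$ for all $g\in U$. Let $\psi_g$ be a unit top eigenvector of $\rho_g$. Its eigenvalue is at least $\operatorname{tr}\rho_g^2>1-\eta$, so the other eigenvalues sum to less than $\eta$. For every coordinate $j$,
$$\psi_g(j)^2\ge(\rho_g)_{jj}-\eta\ge\frac1d-\sqrt\eta-\eta\ge\frac1{2d}.$$

For $v\in g\in U$, set $z_v=\operatorname{sign}(\psi_g(0)\psi_g(v))$. Assign the other variables arbitrarily. The groups outside $U$ meet at most $(h-1)d\Delta<\delta m'$ clauses. Hence some violated clause $C$ has all its groups $g_1,g_2,g_3$ in $U$.

For that clause $z_{v_r}=-s_r$, so
$$|\langle e_0-s_re_{v_r},\psi_{g_r}\rangle|=|\psi_{g_r}(0)|+|\psi_{g_r}(v_r)|\ge\sqrt{2/d}.$$
Put $\Psi=\psi_{g_1}\otimes\psi_{g_2}\otimes\psi_{g_3}$, and let $\hat t=t_C/\sqrt8$, a unit vector. Then $\langle\hat t,\Psi\rangle^2\ge d^{-3}$.

Let $\sigma$ be the marginal of $x$ on these three registers. Since $x\in L_U$, we have $\sigma\hat t=0$. Therefore $\sigma\preceq I-\hat t\hat t^T$, and
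$$\Psi^T\sigma\Psi\le1-d^{-3}.$$

On the other hand, let $P_r$ project register $g_r$ onto $\psi_{g_r}$. These projectors commute, so $I-P_1P_2P_3\preceq\sum_r(I-P_r)$. Thus
$$\Psi^T\sigma\Psi=x^TP_1P_2P_3x>1-3\eta>1-d^{-3}.$$
This is a contradiction. $\square$

Let $f(k)$ be the maximum of $F_U(x)$ over all $U$ with $|U|=k$ and all $x\in L_U$ with $\|x\|\le1$. Then $f(0)=1$.

Take a unit tensor $x\in L_U$ with $|U|=k$, and any $g\in U$. Contracting register $g$ and using (12) gives
$$F_U(x)=\mathbb E_\omega F_{U\setminus\{g\}}(x_\omega)\le f(k-1)\,\mathbb E_\omega\|x_\omega\|^4=f(k-1)\big(\beta-2\operatorname{def}(\rho_g)\big).$$
So $f(k)\le\beta f(k-1)$ for every $k\ge1$. When $k>b-h$, we may choose $g$ by Lemma 8, which gives $f(k)\le(\beta-2\eta)f(k-1)$.

Since $\beta\le3$,
$$f(b)\le\beta^b\Big(1-\frac{2\eta}3\Big)^h\le\beta^b\exp\Big(-\frac{\delta m}{12\Delta d^4}\Big).$$
Together with (11), this proves Proposition 6. $\square$

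### From the $2\to4$ norm to sparse PCA

**Lemma 9.** Let $V$ have $N$ rows, and put $H=\max_{1\le K\le N}\mathrm{OPT}_K(VV^T)/\sqrt K$. Then
$$H^2\le\|V\|_{2\to4}^4\le(1+\ln N)H^2.$$

*Proof.* Let $y=Vw$ with $\|w\|=1$. Cauchy–Schwarz gives $\tau_K(y)\le\sqrt K\|y\|_4^2$. With (1), this proves the first inequality.

The $K$th largest squared entry of $y$ is at most $\tau_K(y)/K\le H/\sqrt K$. Hence $\|y\|_4^4\le H^2\sum_{K\le N}1/K$, which proves the second. $\square$

Suppose sparse PCA has an algorithm with ratio $\alpha=\alpha(N)$. Running it for every $K$ estimates $\|V\|_{2\to4}^4$ within a factor $\alpha^2(1+\ln N)$. An algorithm with ratio $\alpha$ for the norm itself gives the factor $\alpha^4$. In either case, Proposition 6 lets us decide satisfiability for large $m$ whenever
$$\ln\alpha+\ln\ln N=o(m/d^4).\tag{13}$$

**Part (a).** Take $d=\lceil m^{\varepsilon/4}\rceil$. Then $\ln N\le m^{1-\varepsilon/4+o(1)}$ and $m/d^4=\Theta(m^{1-\varepsilon})$. So (13) holds for $\ln\alpha=(\ln N)^{1-\varepsilon}$. The total running time is $\exp(m^{1-\varepsilon/4+o(1)})$, which is within the claimed bound.

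**Part (b).** Take $d=\lceil(\ln m)^{a+a_0}\rceil$ and $a'=4(a+a_0)+1$. The total running time is $\exp(O(m/(\ln m)^a))$. For large $m$ we have $\ln N\le m$, and therefore
$$\ln\alpha=\frac{\ln N}{(\ln\ln N)^{a'}}=O\Big(\frac m{(\ln m)^{a'}}\Big)=o(m/d^4).$$
Again (13) holds. $\blacksquare$

## 6. What remains open

Under the planted clique hypothesis, the optimal exponents in $K$ and in $D$ are both $1/2$. We have not determined the optimal exponent in $N$ alone. Theorems 1 and 2 place it in $[1/4,2/7]$.

Only sparsities $N^{1/2}<K<N^{3/4}$ could push that exponent above $1/4$, since outside this range the ratio $\min(\sqrt K,N/K)$ is already at most $N^{1/4}$. It also remains open whether every constant ratio is NP-hard.

## References

1. M. Asteris, D. Papailiopoulos, G. Karystinos. The sparse principal component of a constant-rank matrix. *IEEE Trans. Inf. Theory*, 2014. arXiv:1312.5891.
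2. S. O. Chan, D. Papailiopoulos, A. Rubinstein. On the approximability of sparse PCA. *COLT*, 2016. arXiv:1507.05950.
3. A. Del Pia, D. Zhou. A randomized algorithm for sparse PCA based on the basic SDP relaxation. arXiv:2507.09148.
4. G. Iakovidis, A. Pensia. Fast algorithms for sparse PCA and robust sparse estimation. arXiv:2609.09701.
5. Q. Berthet, P. Rigollet. Complexity theoretic lower bounds for sparse principal component detection. *COLT*, 2013.
6. M. Brennan, G. Bresler. Optimal average-case reductions to sparse PCA: from weak assumptions to strong hardness. *COLT*, 2019.
7. R. Tang, Y. Han, A. R. Zhang. From reverse detection–estimation gaps to computational lower bounds for norm approximation. arXiv:2604.00966.
8. B. Barak, F. Brandão, A. Harrow, J. Kelner, D. Steurer, Y. Zhou. Hypercontractivity, sum-of-squares proofs, and their applications. *STOC*, 2012.
9. S. B. Hopkins, S. Tiegel. Algorithms with polynomially-improved approximation factors for the $2\to q$ norm, and applications. arXiv:2605.25303.
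10. J. Alman, B. Li, N. Pant, K. Pratt, R. Williams. Finding hypercliques faster than brute force. arXiv:2611.05082.
11. M. Rudelson, R. Vershynin. On sparse reconstruction from Fourier and Gaussian measurements. *Comm. Pure Appl. Math.*, 2008.
12. S. Foucart, H. Rauhut. *A Mathematical Introduction to Compressive Sensing*. Birkhäuser, 2013.
13. S. Arora, R. Ge, T. Ma, A. Moitra. Simple, efficient, and neural algorithms for sparse coding. *COLT*, 2015.
14. A. Bhaskara, M. Charikar, E. Chlamtáč, U. Feige, A. Vijayaraghavan. Detecting high log-densities: an $O(n^{1/4})$ approximation for densest $k$-subgraph. *STOC*, 2010.
15. H. Blier, A. Tapp. A quantum characterization of NP. *Computational Complexity*, 2012.
16. S. Aaronson, S. Beigi, A. Drucker, B. Fefferman, P. Shor. The power of unentanglement. *Theory of Computing*, 2009.
17. A. Harrow, A. Montanaro. Testing product states, quantum Merlin–Arthur games and tensor optimization. *J. ACM*, 2013.
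18. I. Dinur. The PCP theorem by gap amplification. *J. ACM*, 2007.
19. E. Ben-Sasson, M. Sudan. Short PCPs with polylog query complexity. *SIAM J. Comput.*, 2008.
20. C. Papadimitriou, M. Yannakakis. Optimization, approximation, and complexity classes. *J. Comput. System Sci.*, 1991.
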